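# Hölder continuity and its failure for kinetic equations with $p$-growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the Hölder regularity problem for kinetic diffusion equations with $p$-growth posed by Dietert, Niebel and Zacher. Bounded weak solutions of the kinetic $p$-Laplace equation are Hölder continuous for every $1<p<\infty$ and in every dimension $d$. The same holds with continuous coefficients. With measurable coefficients, Hölder continuity holds exactly when $p=2$, or when $d=1$ and $p>2$. In all other cases we construct bounded discontinuous solutions.

## 1. Introduction

Write $z=(t,x,v)\in\mathbb R^{1+2d}$ and $Y=\partial_t+v\cdot\nabla_x$. The operators $\nabla$, $\operatorname{div}$ and $\Delta_p$ act in $v$. For $1<p<\infty$ and $0<\lambda\le\Lambda$, consider
$$Yu=\operatorname{div}J,\qquad J\cdot\nabla u\ge\lambda|\nabla u|^p,\qquad |J|\le\Lambda|\nabla u|^{p-1}.\tag{1}$$
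A *solution* is a bounded function $u$ with $\nabla u\in L^p_{\rm loc}$ that satisfies (1), in distributions, for some measurable $J$. This covers the fluxes $J=A(z,u,\nabla u)$ of [DNZ]. The main example is
$$Yu=\operatorname{div}A_a(\nabla u),\qquad A_a(\xi)=(a\xi\cdot\xi)^{(p-2)/2}a\xi,\tag{2}$$
where the matrix $a(z)$ is symmetric, bounded and uniformly positive definite. For $a=I$ this is the kinetic $p$-Laplace equation $Yu=\Delta_pu$.

**Previous results.** For $p=2$, solutions are Hölder continuous by Wang–Zhang [WZ] and Golse–Imbert–Mouhot–Vasseur [GIMV]. Guerand–Mouhot [GM] gave a quantitative proof, and Garain–Nyström [GN] treated nonlinear fluxes of linear growth. Solutions independent of $x$ are Hölder continuous for all $p$, even with measurable coefficients, by work of DiBenedetto and Chen–DiBenedetto; see [DB].

For kinetic equations with $p\ne2$, the best result I know is due to Dietert, Niebel and Zacher [DNZ]. They prove local boundedness of nonnegative energy subsolutions, and a Besov estimate in $x$, for $2-\frac2{3d+2}<p<2+\frac2d$. They pose the Hölder estimate as an open problem. To my knowledge it was open for every $p\neq2$, even for $Yu=\Delta_pu$ with $d=1$.

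**New results.**

**Theorem 1.** Let $d\ge1$ and $p\in(1,\infty)\setminus\{2\}$. There is $\alpha=\alpha(d,p)>0$ such that, if $a$ is continuous, every solution of (2) in an open set $\Omega$ has a representative in $C^\alpha_{\rm loc}(\Omega)$.

**Theorem 2.** Let $d=1$ and $p>2$. There is $\alpha=\alpha(p,\lambda,\Lambda)>0$ such that every solution of (1) in $\Omega$ has a representative in $C^\alpha_{\rm loc}(\Omega)$.

The Hölder norm on a compact set $K\subset\Omega$ is bounded in terms of $K$, $\Omega$, $\|u\|_\infty$, the structural constants and, in Theorem 1, the modulus of continuity of $a$. The exponents come from a compactness argument and are not explicit.

**Theorem 3.** Suppose that $p>2$ and $d\ge2$, or that $1<p<2$ and $d\ge1$. For some measurable, symmetric, bounded and uniformly positive definite $a$, equation (2) has a solution on $\mathbb R^{1+2d}$ with no representative continuous at the origin.

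Together with the known case $p=2$, this gives the following classification.

**Corollary.** All solutions of (1) are continuous, for all $\lambda$ and $\Lambda$, if and only if $p=2$, or $d=1$ and $p>2$.

**Method.** We start from the kinetic trajectories of Niebel and Zacher [NZ], whose velocity combines the two powers $r$ and $r^{3/2}$. As in [DMNZ], we average along trajectories. The resulting estimate needs the gradient and the flux only in $L^1$, so it gives a De Giorgi lemma and compactness for every $p$. We then study limits of solutions whose amplitude tends to infinity.

Intrinsic scaling is due to DiBenedetto [DB], and compactness is used to reduce oscillation in [GIMV]. The role of the set $\{u=\infty\}$ has a parabolic precedent in [KLP].

We write $p'=p/(p-1)$, and $f\asymp g$ if $f/g$ lies between two positive constants. Infima and oscillations are essential ones.

## 2. Trajectories and a De Giorgi lemma

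Put
$$\mathbb H=\{t<0\},\qquad Q_r=(-r,0)\times B_r\times B_r,\qquad Q(T,R)=(-T,0)\times B_{TR}\times B_R.$$
The class (1) is invariant under $u\mapsto c\pm u$, under $(x,v)\mapsto(-x,-v)$, and under the translations
$$z\mapsto z_0\circ z=(t_0+t,\ x_0+x+tv_0,\ v_0+v).$$
It is also invariant under the scalings
$$u\mapsto k^{-1}u(Tt,TRx,Rv),\qquad k^{p-2}T=R^p.\tag{3}$$

Averaging $w(z_0\circ z)$ smoothly over small $z_0$ with $t_0<0$ is a mollification that commutes with $Y$ and $\nabla$. It gives the following chain rule. Suppose $Yw=\operatorname{div}F+G$, where locally $w\in L^\infty$, $\nabla w\in L^p$, $F\in L^{p'}$ and $G\in L^1$. Then
$$Y\Phi(w)=\operatorname{div}(\Phi'(w)F)-\Phi''(w)F\cdot\nabla w+\Phi'(w)G\tag{4}$$
for $\Phi\in C^2$. By approximation, (4) also holds if $\Phi$ is $C^1$ and piecewise $C^2$.

Let $u\ge0$ solve (1) in a cylinder, and let $\phi$ be a cutoff vanishing near its bottom and sides. Take $\Phi(s)=(k-s)_+^2$ and test (4) with $\phi^p$ times a nonincreasing time cutoff. Young's inequality gives
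$$\int|\nabla(k-u)_+|^p\phi^p\le C\int_{\{u<k\}}\big(k^p|\nabla\phi|^p+k^2|Y\phi^p|\big).\tag{5}$$

**Lemma 4.** Let $N=2+9d/2$. There are integral operators $S_\tau$, $0<\tau\le1$, with smooth kernels and the following property. If $w,\nabla w,F,G\in L^1(\mathbb H)$ and $Yw=\operatorname{div}F+G$, then
$$\|w-S_\tau w\|_1\le C\tau^{1/2}\big(\|\nabla w\|_1+\|F\|_1+\|G\|_1\big),\qquad \|S_\tau w\|_\infty\le C\tau^{-N}\|w\|_1.$$

*Proof.* For $m=(m_1,m_2)\in\mathbb R^{2d}$, take the trajectory of [NZ],
$$\gamma(r)=\Big(t-r^2,\ \ x-r^2v-\tfrac23r^3m_1-\tfrac47r^{7/2}m_2,\ \ v+rm_1+r^{3/2}m_2\Big).$$
It satisfies $\dot\gamma_x=\dot\gamma_t\gamma_v$. Fix a smooth probability density $\chi(s,m)$ with compact support in $(\frac12,1)\times\{|m|<1\}$, and set
$$S_\tau w(z)=\int w(\gamma(\tau s))\,\chi(s,m)\,ds\,dm.$$
The map $(r,m)\mapsto\gamma$ is a diffeomorphism for $r>0$, with absolute Jacobian $2r(2r^{9/2}/21)^d$. So the kernel of $S_\tau$ is smooth and bounded by $C\tau^{-N}$.

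For the first estimate we may assume that $w$ is smooth. Then
$$w(z)-w(\gamma(\tau s))=\int_0^{\tau s}\big[2r(\operatorname{div}F+G)-\dot\gamma_v\cdot\nabla w\big](\gamma(r))\,dr.$$
Direct differentiation shows that
$$(\operatorname{div}F)(\gamma)=\big(-6r^{-1}\nabla_{m_1}+7r^{-3/2}\nabla_{m_2}\big)\cdot[F(\gamma)].$$
Integrating by parts in $m$, we obtain
$$|w-S_\tau w|(z)\le C\int_0^\tau r^{-1/2}\int_{|m|<1}(|\nabla w|+|F|+|G|)(\gamma(r))\,dm\,dr.$$
For fixed $(r,m)$, the map $z\mapsto\gamma(r)$ preserves measure and sends $\mathbb H$ into itself. Integration in $z$ finishes the proof. ∎

**Lemma 5.** There is $\nu=\nu(d,p,\lambda,\Lambda)>0$ with the following property. Let $k^{p-2}T=R^p$, and let $u\ge0$ solve (1) in $Q=Q(T,R)$. If $|\{u\le k\}\cap Q|<\nu|Q|$, then
$$u\ge k/2\quad\text{a.e. in }(-T/2,0)\times B_{TR/2}\times B_{R/2}.$$

*Proof.* By (3), assume $k=T=R=1$. Put $r_j=\frac12+2^{-j-1}$ and $y_j=|\{u<r_j\}\cap Q_{r_j}|$.

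Let $w=\Phi(u)\phi$ for standard cutoffs $\Phi$ and $\phi$. Here $\Phi=1$ on $[0,r_{j+1}]$ and $\Phi=0$ on $[r_j,\infty)$, while $\phi=1$ on $Q_{r_{j+1}}$ and $\phi=0$ on $\mathbb H\setminus Q_{(r_j+r_{j+1})/2}$. By (4), $Yw=\operatorname{div}F+G$ with
$$F=\phi\Phi'(u)J,\qquad G=\Phi(u)Y\phi-\Phi'(u)J\cdot\nabla\phi-\phi\Phi''(u)J\cdot\nabla u.$$
By (5) and Young's inequality, $\|\nabla w\|_1+\|F\|_1+\|G\|_1\le C^{j+1}y_j$. Also $\|w\|_1\le y_j$.

Choose $\tau=(C_0y_j)^{1/N}$, with $C_0$ so large that $|S_\tau w|\le\frac12$. If $\nu$ is small, then $\tau\le1$. Since $w=1$ on the set defining $y_{j+1}$,
$$y_{j+1}\le2\|w-S_\tau w\|_1\le C^{j+1}y_j^{1+1/(2N)}.$$
Hence $y_j\to0$ if $\nu$ is small enough. ∎

## 3. Limits of solutions

We treat two settings together. For an integer $n\ge2$, an *$n$-solution* means:

* **Setting I** ($p\ne2$): a solution of (2) in $Q_n$ with $|a-I|\le1/n$.
* **Setting II** ($d=1$, $p>2$): a solution of (1) in $Q_n$, with $\lambda,\Lambda$ fixed.

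For functions with values in $[0,\infty]$, write $u_j\to u$ if $(1+u_j)^{-1}\to(1+u)^{-1}$ in $L^1(Q_r)$ for every $r$. Let $\mathcal L$ be the set of limits $u:\mathbb H\to[0,\infty]$ of nonnegative $n_j$-solutions with $n_j\to\infty$.

Every such sequence has a convergent subsequence. To see this, let $\Phi$ be smooth and eventually constant, and let $\phi$ be a cutoff. By (4), (5) and Lemma 4, the functions $\Phi(u_j)\phi$ are within $C\tau^{1/2}$ of their images under $S_\tau$ in $L^1$. For fixed $\tau$, these images are uniformly bounded in $C^1$ on bounded sets. So $\Phi(u_j)\phi$ is precompact in $L^1$. Finally, $(1+s)^{-1}$ is a uniform limit of such functions $\Phi$.

A diagonal argument now shows that $\mathcal L$ is compact. It is invariant under the scalings (3), the reflection, and translations with $t_0\le0$. Lemma 5 passes to the limit, so it holds for $u\in\mathcal L$. So does (5), with the right-hand side integrated over all of $\mathbb H$.

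Say that $u$ *vanishes at* $z_0$ if $\inf_{z_0\circ Q_r}u=0$ for all $r>0$. The following holds both for sequences as above and for sequences in $\mathcal L$:
$$\text{if }u_j\to u\text{ and }\inf_{Q_r}u_j\to0\text{ for every }r>0,\text{ then }u\text{ vanishes at }0.\tag{6}$$
Indeed, suppose $u\ge c>0$ on some $Q_r$. Choose $k<c$ and $Q(T,R)\subset Q_r$ with $k^{p-2}T=R^p$. Lemma 5 then applies to $u_j$ for large $j$, which contradicts the hypothesis.

The cutoff argument in the next lemma is in the spirit of [HP].

**Lemma 6 (comparison).** Let $u\in\mathcal L$ and $t_0<0$. Let $b\in C^1([t_0,0]\times\mathbb R^{2d})$, with $b$ and $\nabla b$ bounded and $g=Yb-\Delta_pb$ locally bounded. In Setting II, assume that $b$ is constant. Suppose that:

1. $g\le0$ a.e. on $\{u<b\}$;
2. for each $R$ there is $\tau>0$ such that $u\ge b$ a.e. on $(t_0,t_0+\tau)\times B_R\times B_R$.

Then $u\ge b$ a.e. on $\{t_0<t<0\}$.

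*Proof.* Let $u_j\to u$ be approximating solutions. We have
$$Y(b-u_j)=\operatorname{div}(D_j+e_j)+g.$$
In Setting I, $D_j=A_{a_j}(\nabla b)-A_{a_j}(\nabla u_j)$, and $e_j=A_I(\nabla b)-A_{a_j}(\nabla b)$ tends to zero uniformly. In Setting II, $D_j=-J_j$ and $e_j=0$.

Put $M_j=D_j\cdot\nabla(b-u_j)\ge0$. Then
$$|D_j|\le C\big(M_j^{1/2}+M_j^{1/p'}\big).\tag{7}$$
In Setting II this follows from (1). In Setting I it follows from the boundedness of $\nabla b$ and the standard inequalities
$$|A_a(\xi)-A_a(\eta)|\le C(|\xi|+|\eta|)^{p-2}|\xi-\eta|,$$
$$(A_a(\xi)-A_a(\eta))\cdot(\xi-\eta)\ge c(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2.$$

For $R\ge1$, let $K_R=\{t_0<t<0,\ |(x-tv,v)|<R\}$. Choose a cutoff $\phi=\phi_0((x-tv,v)/R)$ between $K_R$ and $K_{2R}$. Then $Y\phi=0$ and $|\nabla\phi|\le C/R$.

Apply (4) to $b-u_j$ with $\Phi(s)=s_+^q$, where $q\ge3$. Test with $\phi^{p+2}$ times a time cutoff that rises from $0$ to $1$ within the interval given by hypothesis 2. Integrate up to an arbitrary final time, and absorb the terms containing $D_j$ using (7) and Young's inequality.

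Now let $j\to\infty$. The terms containing $e_j$ tend to zero by (5). The time cutoff term tends to zero by hypothesis 2. The term containing $g$ has a nonpositive limit by hypothesis 1. Integrating over the final time, we find that $w=(b-u)_+$ satisfies
$$I(R):=\int_{K_R}w^q\le C\int_{K_{2R}}\big(R^{-2}w^q+R^{-p}w^{q+p-2}\big).$$

If $p>2$, use the boundedness of $w$. If $p<2$, split the last term according to whether $w^{2-p}\ge R^{-1/2}$, and take $q+p-2\ge4d(2-p)$. In both cases,
$$I(R)\le CR^{-1/2}\big(I(2R)+1\big).$$
Starting from $I(R)\le CR^{2d}$, finitely many iterations give $I(R)\le CR^{-1/2}$. Since $I$ is nondecreasing, $I=0$. ∎

## 4. Proof of Theorems 1 and 2

**Proposition 7.** In either setting there is $n$ such that every $n$-solution with $0\le u\le n$ satisfies $\operatorname{osc}_{Q_{1/n}}u\le n-1/n$.

*The proposition implies the theorems.* Translate a given point $z_0$ to the origin. In Setting I, apply the same linear map to $x$ and $v$ so that $a(z_0)=I$. Adding a constant and applying (3) with small $R$ gives an $n$-solution with values in $[0,n]$. These normalisations are uniform for $z_0$ in a compact set.

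Put $\vartheta=1-n^{-2}$. Fix $R$ so small that $R$ and $T=\vartheta^{2-p}R^p$ are both at most $n^{-2}$. Then
$$\vartheta^{-1}\Big(u(Tt,TRx,Rv)-\inf_{Q_{1/n}}u\Big)$$
is again an $n$-solution with values in $[0,n]$. Iteration gives, for the original solution and small $r$,
$$\operatorname{osc}_{z_0\circ Q_r}u\le Cr^\alpha,\qquad\alpha=\frac{\log\vartheta}{\log(TR)}.$$
Locally, each Euclidean ball of radius $r$ lies in a cylinder $z_0\circ Q_{Cr}$. The theorems follow.

*Proof of Proposition 7.* Suppose that $u_n$ is a counterexample for each $n$. Both $u_n$ and $n-u_n$ then have infimum less than $1/n$ on $Q_{1/n}$.

Along a subsequence, $u_n/n$ converges weakly-$*$ to some $f$ with $0\le f\le1$. Replacing $u_n$ by $n-u_n$ if necessary, we may assume $f\not\equiv0$. Along a further subsequence, $u_n\to u\in\mathcal L$, also almost everywhere. On $\{u<\infty\}$ we have $u_n/n\to0$. Together with (6), this shows that
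$$u\text{ vanishes at }0,\qquad u=\infty\text{ a.e. on }\{f>0\},\qquad|\{f>0\}|>0.\tag{8}$$
We show that (8) is impossible.

### 4.1. The case $p<2$

By (5) with $k=n$, the fluxes satisfy $\|J_n/n\|_{L^{p'}(Q_r)}\le C_rn^{2/p'-1}\to0$. Hence $Yf=0$, that is, $f=f_0(x-tv,v)$.

For $h(y)=\exp(-\mu|y|^{p'})$ on $\mathbb R^d$, one computes
$$\Delta_ph=(\mu p')^{p-1}\big(\mu p|y|^{p'}-d\big)h^{p-1}.$$
Given $r>0$, a large $\mu$ therefore gives a function $h_r$ with $\Delta_ph_r\ge h_r^{p-1}\ge h_r$ outside $B_r$.

*Step 1: $u$ vanishes at $(0,0,v_0)$ for every $v_0$.* Otherwise $u\ge c>0$ on $\mathbb H\cap\{t^2+|x|^2<r^2,\ |v-v_0|<r\}$ for some $r>0$. For $0<\eta$ small, put
$$b=\omega(t,x)\,h_r(v-v_0),\qquad\omega=\eta\,(r^2-t^2-|x|^2)_+^{1/(2-p)}.$$
We have $|Y\omega|\le C\eta^{2-p}(1+|v|)\omega^{p-1}$, and $(1+|v|)h_r(v-v_0)^{2-p}$ is bounded. So for small $\eta$, we have $Yb\le\Delta_pb$ where $|v-v_0|\ge r$, and $b\le u$ elsewhere. Lemma 6 with $t_0=-2r$ gives $u\ge b$. Since $b(0)>0$, this contradicts (8).

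*Step 2: blow-up in velocity.* Choose a Lebesgue point $v_0$ of the map $v\mapsto\mathbf 1_{\{f_0(\cdot,v)>0\}}\in L^1_{\rm loc}(\mathbb R^d)$ such that $Z=\{f_0(\cdot,v_0)>0\}$ has positive measure.

Translate $u$ by $(0,0,v_0)$ and apply (3) with $T=1/R$. The resulting element of $\mathcal L$ vanishes at $0$ by Step 1. It is infinite a.e. on $\{f_0(x-tv,v_0+Rv)>0\}$. Let $R\to0$ along a subsequence. By (6), we obtain $\tilde u\in\mathcal L$ that vanishes at $0$ and is infinite a.e. on $\{x-tv\in Z\}$.

*Step 3: a barrier in the variable $x-tv$.* Choose a density point $y_0$ of $Z$, and $r>0$ with $|B_{2r}(y_0)\setminus Z|<\nu|B_r|$. For every $v_1$, Lemma 5 applies to $\tilde u$ in $(0,y_0,v_1)\circ Q(1,r)$, with $k^{p-2}=r^p$. Thus
$$\tilde u\ge k/2\quad\text{a.e. on }\{-\tfrac12<t<0,\ |x-tv-y_0|<r/2\}.$$
Put
$$b=\omega(t)\,h_{r/2}(x-tv-y_0),\qquad\omega=\eta\,(2^{-p-1}-|t|^{p+1})_+^{1/(2-p)}.$$
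Then
$$Yb-\Delta_pb=|t|^p\omega^{p-1}\Big(\tfrac{p+1}{2-p}\eta^{2-p}h_{r/2}-\Delta_ph_{r/2}\Big)(x-tv-y_0).$$
For small $\eta$, this is nonpositive where $|x-tv-y_0|\ge r/2$, and $b\le\tilde u$ elsewhere. Lemma 6 with $t_0=-1$ gives $\tilde u\ge b$. Since $b(0)>0$, this is a contradiction.

### 4.2. The case $p>2$: the infinity set

By (5), the functions $(1-u/k)_+$, $k\ge1$, have $v$-gradients bounded in $L^p_{\rm loc}$. Their limit $\mathbf 1_{\{u<\infty\}}$ therefore lies in $W^{1,p}_{\rm loc}$ as a function of $v$, for a.e. $(t,x)$. So it is independent of $v$. Up to a null set, $\{u=\infty\}=E\times\mathbb R^d$ with $|E|>0$.

Choose a Lebesgue point $t_0<0$ of $t\mapsto\mathbf 1_{E_t}\in L^1_{\rm loc}(\mathbb R^d)$ such that the slice $Z=E_{t_0}$ has positive measure.

Suppose that $|B_r(x_0)\setminus Z|<\nu|B_r|$. For all small $T$, Lemma 5 applies in $(t_0+T/2,x_0,0)\circ Q(T,r/T)$ and gives
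$$u\ge\tfrac12(r^pT^{-p-1})^{1/(p-2)}\quad\text{a.e. on }(t_0,t_0+T/2)\times B_{r/2}(x_0)\times B_{r/(2T)}.\tag{9}$$

### 4.3. Conclusion for $p>2$ in Setting I

Fix $x_0$ and $r$ for which (9) holds. Let $\kappa=d(p-2)+p$. For any $M>0$, the Barenblatt function
$$U(s,y)=s^{-d/\kappa}\Big(M-\tfrac{p-2}{p}\kappa^{-1/(p-1)}\big(|y|s^{-1/\kappa}\big)^{p'}\Big)_+^{(p-1)/(p-2)}$$
is $C^1$ and solves $U_s=\Delta_pU$ for $s>0$. Consequently
$$b=U\Big(s_0+\frac{(t-t_0)^{p+1}}{p+1},\ x-x_0-(t-t_0)v\Big)$$
solves $Yb=\Delta_pb$ for $t\ge t_0$.

Choose $M$ so large that $b(0)>0$ for every $s_0\in(0,1)$. Then choose $s_0$ so small that $U(s_0,\cdot)$ is supported in $B_{r/4}$. By (9) with small $T$, hypothesis 2 of Lemma 6 holds. Hence $u\ge b$, which contradicts (8).

### 4.4. Conclusion in Setting II

It suffices to show that $Z$ has full measure in $\mathbb R$. Then (9) holds for $x_0=0$ and every $r$, and Lemma 6 with $b=1$ contradicts (8).

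*Step 1: blow-up in time.* For a.e. $(t,x)$, the truncations of an element of $\mathcal L$ are continuous in $v$. So each element has a trace on $\{v=0\}$, with values in $[0,\infty]$. For bounded sets $K$ of points $(t,x)$ and $0<\delta<1$,
$$\|w(\cdot,0)\|_{L^1(K)}\le\delta^{-1}\|w\|_{L^1(K\times(0,1))}+C_K\delta^{1/p'}\|\partial_vw\|_{L^p(K\times(0,1))}.$$
By (5), convergence in $\mathcal L$ therefore implies convergence of the traces of all truncations. The same inequality, applied to $(1-u/k)_+-\mathbf 1_{\{u<\infty\}}$, shows that $u(t,x,0)<\infty$ a.e. outside $E$.

We may thus also require that $t_0$ is a Lebesgue point of $t\mapsto(1+u(t,\cdot,0))^{-1}$, and that $u(t_0,x,0)<\infty$ for a.e. $x\notin Z$. Let $\tilde u\in\mathcal L$ be a subsequential limit of
$$R^{-(p+1)/(p-2)}\,u(t_0+t/R,\ x,\ Rv)\qquad(R\to\infty).$$
Then, almost everywhere,
$$\tilde u(t,x,v)=\infty\ \text{ if }x\in Z,\qquad\tilde u(t,x,0)=0\ \text{ if }x\notin Z.\tag{10}$$

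Suppose that $Z$ does not have full measure. After a reflection if necessary, there are bounded sets $Z_1\subset Z$ and $Z_0\subset\mathbb R\setminus Z$ of positive measure, with $Z_1$ to the left of $Z_0$. The function
$$\psi(x)=\int_{-\infty}^x\Big(\frac{\mathbf 1_{Z_1}}{|Z_1|}-\frac{\mathbf 1_{Z_0}}{|Z_0|}\Big)$$
is nonnegative, Lipschitz and compactly supported.

*Step 2: no flux crosses $v=0$.* For $0<\varepsilon<1$, put
$$\mu(s)=\min(s/\varepsilon,1)\mathbf 1_{\{s<1\}},\qquad\Phi(s)=\int_s^\infty2(1-\sigma)\mu(\sigma)\,d\sigma.$$
Then $|\Phi'|\le2\mu$ and $\Phi''\ge2\mu-2\varepsilon^{-1}\mathbf 1_{\{s<\varepsilon\}}$. Moreover, $\Phi'$ is Lipschitz and vanishes at $0$ and on $[1,\infty]$. By (10), $\Phi'(\tilde u)$ has zero trace on $\{v=0\}$.

Choose cutoffs $\theta\in C_c^\infty(-3,0)$ and $\chi\in C_c^\infty(-2,2)$, equal to $1$ on $[-2,-1]$ and $[-1,1]$ respectively. For $T,R\ge1$, set
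$$\varphi=\theta(t/T)\,\psi(x)\,\chi(v/R)^p\min(v_+/\delta,1).$$
Let $u_j\to\tilde u$ be approximating solutions. By (4),
$$-\int\Phi(u_j)Y\varphi=-\int\Phi'(u_j)J_j\,\partial_v\varphi-\int\Phi''(u_j)J_j\,\partial_vu_j\,\varphi.$$
We bound the right-hand side from above in three parts.

* Combine the term where $\partial_v$ falls on $\chi(v/R)^p$ with the part $2\mu$ of $\Phi''$. By Young's inequality, they contribute at most $CTR^{1-p}$.
* By (5) with $k=\varepsilon$, the part $-2\varepsilon^{-1}\mathbf 1_{\{s<\varepsilon\}}$ contributes at most $C_{T,R}\,\varepsilon$.
* By (5) and Hölder's inequality, the remaining term is at most $C_{T,R}\,\delta^{-1}\|\Phi'(u_j)\|_{L^p(K_\delta)}$, where $K_\delta=(-3T,0)\times\operatorname{supp}\psi\times(0,\delta)$.

Because the trace vanishes, the limit of the last bound as $j\to\infty$ is at most $C_{T,R}\|\partial_v[\Phi'(\tilde u)]\|_{L^p(K_\delta)}$. This tends to zero with $\delta$.

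Let $j\to\infty$, then $\delta\to0$, then $\varepsilon\to0$. The function $w=(1-\tilde u)_+$ vanishes for $x\in Z_1$, so we obtain
$$\int_{-2T}^{-T}\int_{Z_0}\int_0^1v\,w^2\,dv\,dx\,dt\le CR+CTR^{1-p},\tag{11}$$
with $C$ independent of $T$ and $R$.

On the domain of integration in (11), estimate (5) gives $\int|\partial_vw|^p\le CT$. Also $w=1$ at $v=0$. By Chebyshev's and Hölder's inequalities, for at least half of the points $(t,x)$ we have $w\ge\frac12$ on a fixed interval $0<v<c$. So the left-hand side of (11) is at least $c'T$, with $c'>0$ independent of $T$ and $R$.

Divide by $T$, let $T\to\infty$, and then let $R\to\infty$. This contradiction proves Proposition 7. ∎

## 5. Theorem 3 for $p>2$

For both parts of Theorem 3, it suffices to construct a discontinuous solution of (1). Indeed, where $\xi=\nabla u\ne0$, put
$$\eta=(J\cdot\xi)^{(2-p)/p}J,\qquad a=\frac{\eta\otimes\eta}{\eta\cdot\xi}+I-\frac{\xi\otimes\xi}{|\xi|^2},$$
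and put $a=I$ elsewhere. Since $\eta\cdot\xi\asymp|\xi|^2$ and $|\eta|\le C|\xi|$, the matrix $a$ is bounded and uniformly positive definite. Also $a\xi=\eta$, so $A_a(\xi)=J$.

We may add variables on which $u$ does not depend. So it suffices to treat the lowest dimension in each case.

Let $p>2$ and $d=2$. Our solution depends only on $x=x_1$ and $v=r(\cos\theta,\sin\theta)$. Let $e_r,e_\theta$ be the polar frame, and define
$$\zeta=\frac{x}{r^{p+1}},\qquad g(\theta)=\int_{\pi/2}^\theta|\sin s|^{1/(p-1)}\operatorname{sgn}(\sin s)\,ds,\qquad h=3-g.$$
Then $g(\theta+\pi)=-g(\theta)$ and $|g|<2$.

**The region $|\zeta+g|\le3$.** Put $c_p=p^2+p-3$ and $\hat\zeta=|\zeta|^{p-2}\zeta$. Define
$$u=\zeta+g(\theta),\qquad J=r^{1-p}\Big(-\varepsilon\hat\zeta\cos2\theta\;e_r+\sin\theta\,(1-\varepsilon c_p\hat\zeta\cos\theta)\,e_\theta\Big).$$
The terms containing $\varepsilon$ cancel in the divergence, and $\operatorname{div}J=r^{-p}\cos\theta=Yu$. Since $r\nabla u=-(p+1)\zeta e_r+g'e_\theta$,
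$$r^pJ\cdot\nabla u=\varepsilon(p+1)|\zeta|^p\cos2\theta+|\sin\theta|^{p'}(1-\varepsilon c_p\hat\zeta\cos\theta).$$
Here $|\zeta|\le5$, and $\cos2\theta\ge1-2|\sin\theta|^{p'}$ because $p'<2$. For a small fixed $\varepsilon>0$, it follows that
$$r^pJ\cdot\nabla u\ge\varepsilon|\zeta|^p+\tfrac12|\sin\theta|^{p'}\ge c\,|r\nabla u|^p.$$
Also $r^{p-1}|J|\le C(|\zeta|^{p-1}+|\sin\theta|)\le C|r\nabla u|^{p-1}$. So (1) holds in this region.

Let $\mathbf n=(p+1)e_r+(h'/h)e_\theta$. On the interface $\zeta=h(\theta)$ we have $r\nabla u=-h\mathbf n$. Therefore
$$S(\theta):=-r^{p-1}J\cdot\mathbf n\,\big|_{\zeta=h(\theta)}$$
is continuous, periodic and positive.

**The region $x>r^{p+1}h(\theta)$.** Put
$$s=\frac{r^{p+1}h}{x}\in[0,1),\qquad\gamma=\frac{p-1}{p-2}>1,\qquad\omega=\frac{p-2}{p+1}<1.$$
Note that $r\nabla\log s=\mathbf n$. For a constant $L>0$ and a periodic function $K(\theta)$ to be chosen, define
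$$u=3+(p-2)L\big(1-s^{1/(p-2)}\big),\qquad J=r^{1-p}s^\gamma(Pe_r+Ke_\theta),\qquad P=-\frac{S+Kh'/h}{p+1}.$$
Then $u$ and $J\cdot\mathbf n$ are continuous across the interface. We compute
$$Yu=Lr^{-p}s^\gamma\frac{\cos\theta}{h},\qquad\operatorname{div}J=r^{-p}s^\gamma\big((2-p)P+K'-\gamma S\big).$$
The equation is therefore equivalent to
$$(h^\omega K)'=Lh^{\omega-1}\cos\theta+(\gamma-\omega)h^\omega S.\tag{12}$$
Integration by parts gives
$$\int_0^{2\pi}h^{\omega-1}\cos\theta\,d\theta=-(1-\omega)\int_0^{2\pi}h^{\omega-2}|\sin\theta|^{p'}d\theta<0.$$
So there is $L>0$ for which the right-hand side of (12) has mean zero. For this $L$, equation (12) has a periodic $C^1$ solution $K$.

Since $r\nabla u=-Ls^{1/(p-2)}\mathbf n$, we have
$$J\cdot\nabla u=LSr^{-p}s^{p/(p-2)}\asymp|\nabla u|^p,\qquad|J|\le C|\nabla u|^{p-1}.$$
Both $J$ and $\nabla u$ tend to zero as $v\to0$ with $x>0$. Hence no source appears on that half-line.

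**Completion.** Define the solution in the remaining region by $u(-x,-v)=-u(x,v)$ and $J(-x,-v)=J(x,v)$. The formulas in the first region already have these symmetries. We obtain a bounded function satisfying (1) away from $(x,v)=0$.

With $\rho=|v|+|x|^{1/(p+1)}$, we have $|\nabla u|\le C/\rho$ and $|\{\rho<\delta\}|\asymp\delta^{p+3}$. Hence $\nabla u\in L^p_{\rm loc}$. Cutting off a test function at $\rho\asymp\delta$ produces an error $O(\delta^3)$, so the equation holds everywhere.

Finally, $u$ is nonconstant and invariant under $(x,v)\mapsto(\ell^{p+1}x,\ell v)$. Its oscillation is therefore the same positive number in every neighbourhood of the origin. ∎

## 6. Theorem 3 for $1<p<2$

Let $d=1$ and $\beta=p/(2-p)$, so that
$$(\beta+1)(p-1)=\beta-1>\tfrac{p-1}{p+1}.\tag{13}$$
A function has *degree $j$* if it is multiplied by $\ell^j$ under $(t,x,v)\mapsto(\ell^pt,\ell^{p+1}x,\ell v)$.

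Define $\rho(t,x)>0$ by $t^2\rho^{-2p}+x^2\rho^{-2p-2}=1$. This function has degree one, is even in $x$, and is smooth away from the origin. For $s\ge1$,
$$s^{-1/(p+1)}\rho(t,x)\le\rho(t,x/s)\le\rho(t,x).\tag{14}$$

We construct a bounded $u$ of degree zero, increasing in $v$, with $Yu=\partial_vJ$ and $J\asymp(\partial_vu)^{p-1}$. It is the sum of two tails and a narrow core.

### 6.1. The level curves of the tails

**Lemma 8.** There is a function $W(t,y)$ of degree one, locally Lipschitz away from the origin, with the following property. If
$$\mathcal B=W_t+WW_y,\qquad H(t,y)=\int_1^\infty s^{-\beta}\mathcal B(t,y/s)\,ds,$$
then, almost everywhere,
$$W\asymp W-yW_y\asymp\rho,\qquad H\asymp\rho^{1-p},\qquad|H(t,y)-H(t,-y)|\le C|y|\rho^{-2p}.$$

*Proof.* Let $\tau=t|y|^{-p/(p+1)}$, and define
$$W=\begin{cases}8|t|^{1/p}+2y/|t|,&\tau\le-1,\\ |y|^{1/(p+1)}h_\pm(\tau),&-1\le\tau\le\frac1{10},\ \pm y>0,\\ 10(10t)^{1/p},&\tau\ge\frac1{10}.\end{cases}$$
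Here $h_+=10$. For a small $\delta>0$, the function $h_-$ is piecewise affine with nodes
$$h_-(-1)=6,\qquad h_-(-1+\delta)=\tfrac{2+\delta}{10},\qquad h_-(0)=\tfrac3{10},\qquad h_-(\tfrac1{10})=10.$$
The pieces match continuously. In the middle range, at $y=\pm1$ and with $h=h_\pm$,
$$W-yW_y=\tfrac p{p+1}(h+\tau h'),\qquad\mathcal B=h'\pm\tfrac1{p+1}h(h-p\tau h').\tag{15}$$
Inspection of the pieces gives $W\asymp W-yW_y\asymp\rho$.

Call $\{y<0,\ -1<\tau<-1+\delta\}$ the *layer*. Outside the layer, $\mathcal B\ge c\rho^{1-p}$:

* For $\tau\le-1$, we have $\mathcal B=(16-8/p)|t|^{1/p-1}+6y/t^2\ge2|t|^{1/p-1}$.
* For $h_+$, formula (15) gives $100/(p+1)$.
* For the last two pieces of $h_-$, it gives at least $1/40$ and $47$ respectively.
* For $\tau\ge\frac1{10}$, we have $\mathcal B=W/(pt)$.

By (13) and (14), the integral defining $H$ converges and $|H|\le C\rho^{1-p}$. Near the $t$-axis, $H(t,y)-H(t,-y)$ is zero for $t>0$, and is a constant multiple of $y/t^2$ for $t<0$. This proves the last assertion.

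It remains to bound $H$ from below. This is immediate if the path $s\mapsto(t,y/s)$ avoids the layer. Otherwise, scale to $(t,y)=(-1,-X)$ with $X\ge1$. Then
$$H=X^{1-\beta}\int_0^X\xi^{\beta-2}\mathcal B(-1,-\xi)\,d\xi.\tag{16}$$
The interval $0<\xi<1$ contributes to this integral a positive constant independent of $\delta$.

In the layer, (15) gives $\mathcal B(\tau,-1)=|h'|\big(\frac p{p+1}h-1\big)+O(1)$, uniformly in $\delta$. Change variables in (16) from $\xi$ to $\tau=-\xi^{-p/(p+1)}$. The resulting weight is $\frac{p+1}p+O(\delta)$. So any initial portion of the layer contributes
$$\frac{p+1}p\int_{h_1}^6\Big(\frac p{p+1}h-1\Big)dh+O(\delta)$$
for some $h_1\in[0,6]$. The last integral is at least $(6-h_1)(2+h_1)/4\ge0$.

Fix $\delta$ small. The integral in (16) is then at least a positive constant up to the end of the layer. Beyond the layer, $\mathcal B(-1,-\xi)\ge c\rho(-1,-X)^{1-p}$ for $\xi\le X$. Thus the integral is at least $cX^{\beta-1}\rho(-1,-X)^{1-p}$, as required. ∎

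For $(t,x)\ne0$ and $s\ge1$, put $V(t,x,s)=sW(t,x/s)$. Then
$$V_s\asymp\rho(t,x/s),\qquad V_t+VV_x=s\mathcal B(t,x/s),\qquad V\ge cs^{p/(p+1)}\rho(t,x).$$
Define $s=s(t,x,v)$ by $V(t,x,s)=v$ if $v\ge W(t,x)$, and by $s=1$ otherwise. Set
$$u_+=\frac{1-s^{-\beta}}\beta,\qquad J_+=\int_s^\infty\xi^{-\beta}\mathcal B(t,x/\xi)\,d\xi=s^{1-\beta}H(t,x/s).$$
The function $s$ is locally Lipschitz, and $Ys=-s\mathcal B(t,x/s)\,\partial_vs$. Hence $Yu_+=\partial_vJ_+$.

For $v<W$ we have $u_+=0$ and $J_+=H(t,x)$. For $v>W$ we have $\partial_vu_+=s^{-\beta-1}/V_s$. By (13), (14) and Lemma 8,
$$J_+\asymp(\partial_vu_+)^{p-1},\qquad cv^{-C}\le\partial_vu_+\le C\qquad\text{if }\rho(t,x)=1\text{ and }v>W.\tag{17}$$

The lower tail will be the reflection of $u_+$. The fluxes at the inner ends of the two tails differ by
$$D(t,x)=H(t,x)-H(t,-x).$$
The core must account for this difference.

### 6.2. The position and width of the core

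**Lemma 9.** For small $\eta>0$ there are functions $m(t,x)$ and $\sigma(t,x)>0$ of degree one, locally Lipschitz away from the origin, such that
$$m_t+mm_x+\sigma\sigma_x=-\eta D.\tag{18}$$
On $\{\rho=1\}$ they satisfy $|m|+|m_x|\le C\eta$ and $\eta^2\le\sigma\le C\eta^{1/4}$. At each point of this curve, either
$$\sigma_t\ge-C\eta^2,\ \ |\sigma_x|\le C\eta^2,\qquad\text{or}\qquad\sigma_t\ge c\eta^{1/4},\ \ |\sigma_x|\le C\eta^{3/4}.\tag{19}$$
The constants are independent of $\eta$.

*Proof.* Let $\mathcal X$ be the Banach space of measurable functions $G(t,x)$ of degree $1-p$, odd in $x$, with
$$\|G\|=\operatorname{ess\,sup}\frac{|G|\rho^{2p}}{|x|}<\infty.$$
It contains $D$ and $\rho\rho_x$. The functional $\kappa(G)=\int_{\mathbb R}G(t,1)\,dt$ is bounded on $\mathcal X$.

Choose $\psi\ge0$ of degree two, even in $x$, smooth away from the origin, and supported in $\{1\le t|x|^{-p/(p+1)}\le2\}$. By homogeneity, $\kappa(\psi_x)=\frac{p+2}{p+1}\int\psi(t,1)\,dt$. Normalise $\psi$ so that $\kappa(\psi_x)=1$.

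For $G\in\mathcal X$, put
$$m[G](t,x)=\int_{-\infty}^t\big(G-\kappa(G)\psi_x\big)(t',x)\,dt'.$$
The integral over all of $\mathbb R$ vanishes. Integrating from $-\infty$ when $t\le0$, and from $+\infty$ when $t>0$, gives $|m|\le C\|G\||x|\rho^{-p}$. Euler's identity $(p+1)xm_x=m-ptm_t$ then gives $|m_x|\le C\|G\|\rho^{-p}$.

Thus $m[G]$ is locally Lipschitz away from the origin, and $(G_1,G_2)\mapsto m[G_1]\,\partial_xm[G_2]$ is a bounded bilinear map on $\mathcal X$. For small $\eta$, the contraction principle gives a solution of
$$G=-\eta D-\eta^4\rho\rho_x-m[G]\,\partial_xm[G],\qquad\|G\|\le C\eta.$$
Set
$$m=m[G],\qquad\sigma^2=\eta^4\rho^2+\eta^{1/2}t_+^{2/p}+2\kappa(G)\psi.$$
Then (18) holds. On $\{\rho=1\}\cap\operatorname{supp}\psi$ we have $t\ge c$, so the middle term dominates both $\sigma^2$ and $\partial_t\sigma^2$. This gives the second alternative in (19). Off $\operatorname{supp}\psi$, the first alternative follows from $\sigma\ge\eta^2$ and the monotonicity of $t_+^{2/p}$. ∎

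### 6.3. The solution

Let $\Gamma$ be the standard normal distribution function, and put $\theta=(v-m)/\sigma$. By (18),
$$-\sigma Y\theta=-\eta D+\theta\big(\sigma_t+(m\sigma)_x\big)+(\theta^2-1)\sigma\sigma_x.$$
Since $\Gamma''=-\theta\Gamma'$, the function $u_0=\eta^{-1}\Gamma(\theta)$ satisfies
$$Yu_0=\partial_v\big(D\,\Gamma(\theta)+\mathcal R\big),\qquad\mathcal R=\eta^{-1}\big(\sigma_t+(m\sigma)_x+\theta\sigma\sigma_x\big)\Gamma'(\theta).$$
Define
$$u=u_+(t,x,v)-u_+(t,-x,-v)+u_0,$$
$$J=J_+(t,x,v)+J_+(t,-x,-v)-H(t,x)+D\,\Gamma(\theta)+\mathcal R.$$
Then $Yu=\partial_vJ$ for $(t,x)\ne0$. We claim that $J\asymp(\partial_vu)^{p-1}$ for a small fixed $\eta$. Both sides have degree $1-p$, so we may assume $\rho(t,x)=1$.

*The range $-W(t,-x)<v<W(t,x)$.* Here
$$J=\Gamma(\theta)H(t,x)+\big(1-\Gamma(\theta)\big)H(t,-x)+\mathcal R.$$
In the first case of (19), $\mathcal R\ge-C\eta^{1/4}$. In the second case, $\mathcal R\ge(c\eta^{-3/4}-C-C|\theta|)\Gamma'(\theta)$. So the negative part of $\mathcal R$ tends to zero uniformly as $\eta\to0$. For a small fixed $\eta$, we get $J\asymp1$. Since $\theta$ is bounded in this range, also $\partial_vu=\Gamma'(\theta)/(\eta\sigma)\asymp1$. These last constants may depend on $\eta$.

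*The range $v>W(t,x)$.* Here
$$J=J_+(t,x,v)-D\big(1-\Gamma(\theta)\big)+\mathcal R.$$
We have $v\ge c$ and $\theta\ge c\eta^{-1/4}v$. Therefore
$$|D|\big(1-\Gamma(\theta)\big)+|\mathcal R|+\partial_vu_0\le C\eta^{-C}\exp\big(-c\eta^{-1/2}v^2\big).$$
By (17), for small $\eta$ this is at most half of both $J_+$ and $\partial_vu_+$. The claim then follows from (17).

*The range $v<-W(t,-x)$.* Here $J=J_+(t,-x,-v)+D\,\Gamma(\theta)+\mathcal R$, and the same argument applies.

So the bounded function $u$ satisfies (1) away from the line $t=x=0$. We have $0<\partial_vu\le C/\rho$, and the set $\{\rho<\delta\}\subset\mathbb R^2$ has measure comparable to $\delta^{2p+1}$. Hence $\partial_vu\in L^p_{\rm loc}(\mathbb R^3)$ and $J\in L^{p'}_{\rm loc}(\mathbb R^3)$. Cutting off a test function at $\rho\asymp\delta$ produces an error $O(\delta^p)$. The equation therefore holds on all of $\mathbb R^3$.

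Finally, $u$ is nonconstant and has degree zero. Its oscillation is the same positive number in every neighbourhood of the origin. With the reduction at the start of Section 5, this proves Theorem 3. ∎
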